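\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{mainagain}{Theorem \ref{thm:main} (restated)}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\tail}{\overline{\Phi}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pip}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\newcommand{\Cp}{\mathrm{Cap}}
\newcommand{\Round}{\mathsf{Round}}

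\title{Coloring Partially 3-Colorable Graphs with $O(n^{0.14})$ Colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph on $n$ vertices is $(1-\epsilon)$-partially $3$-colorable if it becomes $3$-colorable after at most $\epsilon n$ vertices are deleted. Ghoshal, Louis and Raychaudhury showed how to color all but an $O(\epsilon/\gamma)$ fraction of such a graph with $\tilde O(n^{0.25+O(\sqrt\gamma)})$ colors. They asked whether the better bounds known for exactly $3$-colorable graphs can be matched.

We give a randomized polynomial time algorithm that colors all but an $O(\epsilon)$ fraction of the vertices with $O(n^{0.14})$ colors. This is an improvement even for $\epsilon=0$, where the best previous bound was $O(n^{0.1537})$, due to Deguchi, Kawarabayashi, Yoneda and Yoneda. The algorithm rounds a constant level of the Lasserre hierarchy and has no degree reduction step. Its analysis rests on two entropy inequalities for a two-step random walk driven by Brownian motion.
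\end{abstract}

\section{Introduction}

Coloring a $3$-colorable graph with few colors is one of the oldest problems in approximation algorithms \cite{Wig83,Blu94,KMS98}. The promise in this problem is brittle, since a single corrupted vertex can destroy it. Ghoshal, Louis and Raychaudhury \cite{GLR19} studied the following weaker promise.

\begin{definition}
A graph $G=(V,E)$ is \emph{$(1-\epsilon)$-partially $3$-colorable} if some set of at least $(1-\epsilon)|V|$ vertices induces a $3$-colorable subgraph.
\end{definition}

Given such a graph on $n$ vertices, the goal is to discard few vertices and color the rest with few colors. The main theorem of \cite{GLR19} discards at most $(3\epsilon/\gamma)n$ vertices and uses $\tilde O(n^{0.25+O(\sqrt\gamma)})$ colors, for any $\gamma\in[\epsilon,1/100]$. That paper leaves open whether one can match the exponent known for $3$-colorable graphs, which was then just below $0.2$ and is now $0.1537$ \cite{DKYY26}. Both of these bounds use combinatorial algorithms for dense graphs. Such algorithms draw exact conclusions, for instance that two vertices agree in every $3$-coloring, and these conclusions fail in the presence of bad vertices.

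\subsection{Our Results}

We answer this question, with an exponent below the best one known in the exact case.

\begin{theorem}\label{thm:main}
There are an absolute constant $C$ and a randomized polynomial time algorithm with the following guarantee. Given a $(1-\epsilon)$-partially $3$-colorable graph $G=(V,E)$ on $n$ vertices and a rational $\gamma\in(0,1]$, it outputs a set $S$ with $|S|\le(2\epsilon/\gamma)n$ and a proper coloring of $G[V\setminus S]$. With high probability the coloring uses $O(n^{0.1398+C\sqrt\gamma})$ colors.
\end{theorem}

The algorithm does not need to know $\epsilon$, and the constant in the $O(\cdot)$ is absolute. Taking $\gamma$ to be a small constant gives the following.

\begin{corollary}\label{cor:partial}
In randomized polynomial time, one can delete $O(\epsilon n)$ vertices from a $(1-\epsilon)$-partially $3$-colorable graph and color the rest with $O(n^{0.14})$ colors.
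\end{corollary}

Taking $\epsilon=0$ and $\gamma=1/n$ gives a new bound for the classical problem.

\begin{corollary}\label{cor:exact}
In randomized polynomial time, one can color a $3$-colorable graph with $O(n^{0.1398})$ colors.
\end{corollary}

\subsection{Related Work}

\paragraph{$3$-colorable graphs.}
Wigderson \cite{Wig83} and Blum \cite{Blu94} obtained the exponents $1/2$ and $3/8$ combinatorially. Karger, Motwani and Sudan \cite{KMS98} reached $1/4$ by rounding a semidefinite program (SDP). Later work combined SDP rounding for small degrees with combinatorial methods for large degrees \cite{BK97,ACC06,Chl07,KT17,KTY24}, reaching $0.19747$. In 2026, better analyses on the SDP side gave $0.19539$ \cite{BHL26}, $0.17794$ \cite{MM26}, $0.1751$ \cite{NT26} and $4/23$ \cite{Ana26}. The best bound we know of is the exponent $0.1537$ of Deguchi, Kawarabayashi, Yoneda and Yoneda \cite{DKYY26}. It uses the algorithm of \cite{KTY24} for large degrees.

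\paragraph{Partially $3$-colorable graphs.}
We know of no paper that states an improvement of the worst-case bound of \cite{GLR19}, but one can be read off from \cite{DKYY26}. The graph left by the thresholding step of \cite{GLR19} is vector $(3+O(\gamma))$-colorable, and \cite{DKYY26} round vector $k$-colorings for every real $k>2$. Their exponent at $k=3$ is $0.1836$. No argument using only vector $3$-colorability can go below $0.157$ \cite{FLS04}. Stronger guarantees are known for graphs of low threshold rank \cite{KLT17,Hsi25}. For a semi-random model, \cite{GLR19} reduce the partial problem to the exact one.

\paragraph{Sources of our techniques.}
The steps of our algorithm come from earlier work, and our contribution is the analysis. Deleting the vertices of large SDP weight is from \cite{GLR19}. Gaussian threshold rounding is from \cite{KMS98}, and the variant that removes a maximal matching is from Arora, Chlamt\'a\v{c} and Charikar \cite{ACC06}. They also introduced the study of two-step walks when this rounding fails. Chlamt\'a\v{c} \cite{Chl07}, building on Blum's use of second neighborhoods, used the Lasserre hierarchy to round the vertices that often share a color with a root; see also \cite{BHL26}. Our Lemma~\ref{lem:exchange} plays the role of the arguments in \cite{NT26,DKYY26} that extend Gaussian covers along walks until a union bound is violated. Those papers use Ehrhard's inequality and a degree bound. We use F\"ollmer's drift \cite{Fol85}, in the manner of Lehec's proofs of Gaussian inequalities \cite{Leh13}.

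\subsection{Discussion and Proof Overview}

This subsection is informal. We solve a Lasserre relaxation in which a vertex may be left uncolored, and delete the vertices that are uncolored with probability above $\gamma$. It then suffices to find independent sets of size about $n^{1-\theta}$, with $\theta$ near $0.14$. We try two ways to do so. The first keeps the vertices whose vectors have Gaussian projection at least $t=\sqrt{2\theta\ln n}$, and removes a maximal matching. The second fixes a vertex $x$ and considers its \emph{cap}, the set of vertices that have the color of $x$ with probability at least about $1/2$. A cap is nearly vector $2$-colorable, so a large cap yields a large independent set.

\textbf{A walk driven by Gaussians.}
Suppose both attempts fail. A random matched edge $(X,Y)$ defines a reversible random walk. Identify the colors with $\mathbb Z_3$, so that each edge $xy$ has a color difference $a_{xy}=\pm1$, which the relaxation represents by a unit vector. The failure of the first attempt lets us steer the walk: given $X$ and an independent Gaussian vector, we can choose $Y$ so that $a_{XY}$ has projection $\lambda=\sqrt3\,t$ on it.

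\textbf{Two entropy bounds.}
Take two steps $X,Y,Z$, with color differences $a$ and $b$. The sum $a+b$ is determined by $X$ and $Z$. If one Gaussian could steer both steps without interference, then $a+b$ would have projection $2\lambda$ and squared length at most $2$. This would force $H(Z\mid X)\ge\lambda^2=6\theta\ln n$. But $Z$ typically lies in the cap of $X$, so $H(Z\mid X)\le(1-\theta)\ln n$, and we would get $\theta\le1/7$. For a second bound, start from a vertex that is already as well aligned with the Gaussian as possible. Two more steps cannot improve it, and without interference this would give $\theta\le1/9$.

\textbf{Interference.}
In reality, conditioning on one step distorts the Gaussian seen by the next. Earlier analyses bound this loss using the maximum degree. We instead reveal the Gaussian gradually, as a Brownian motion. The loss is then governed by how well a step can be predicted from part of the path. Predictable steps weaken the second bound. However, they also cost extra entropy, which helps the first. A fixed linear combination of the two bounds eliminates all the unknown quantities and gives $\theta<0.1398$.

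No degree appears in this argument. The identities it needs involve at most three vertices, and they hold up to $O(\sqrt\gamma)$ when vertices may be uncolored. This is why it applies to partially colorable graphs.

\section{Preliminaries}

Logarithms are natural. We write $H$ for entropy and $I$ for mutual information. In a finite dimensional Euclidean space, $\ip{\cdot}{\cdot}$ and $|\cdot|$ denote the inner product and norm. The standard Gaussian tail satisfies $e^{-t^2/2}/(6t)\le\tail(t)\le e^{-t^2/2}$ for $t\ge1$. Suppose $g$ is a standard Gaussian vector, and $f$ is a random vector that may depend on $g$ and takes at most $K$ values, each of norm at most $\rho$. The usual bound on a maximum of Gaussians gives
\begin{equation}\label{eq:max}
|\E\ip{g}{f}|\le\rho\sqrt{2\ln K}.
\end{equation}

\paragraph{Pseudo-colorings.}
Let $\Omega$ be the set of maps $\sigma:V\to\mathbb Z_3\cup\{*\}$ such that no edge $xy$ has $\sigma_x=\sigma_y\ne *$. We call $x$ \emph{colored} if $\sigma_x\neq *$. A function on $\Omega$ has \emph{degree at most $r$} if it is a sum of functions that each depend on at most $r$ coordinates.

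\begin{definition}
A \emph{pseudo-coloring} is a linear functional $\pE$ on the real functions on $\Omega$ of degree at most $10$, such that $\pE[1]=1$ and $\pE[f^2]\ge0$ for every $f$ of degree at most $5$. The \emph{weight} of a vertex $x$ is $w_x=\pE[\mathbf 1(\sigma_x=*)]$.
\end{definition}

This is a level of the Lasserre hierarchy \cite{Las01}. A nonnegative function of at most five coordinates is a square, so $\pE$ is nonnegative on it. The indicators of the events ``$\sigma$ extends $\tau$'', where $\tau$ is a proper $3$-coloring of at most ten vertices, form a basis for the domain of $\pE$. In this basis, pseudo-colorings are the feasible points of an SDP of polynomial size. The SDP is bounded, and the uniform distribution on those $\sigma$ that color at most five vertices is strictly feasible. So in polynomial time we can find a pseudo-coloring that minimizes a linear objective up to an exponentially small error. As is customary, we treat Gram decompositions and Gaussian sampling as exact.

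\paragraph{Vectors for vertices and edges.}
For $r\in\{2,4\}$, let $\cR_r$ be the space of real functions of degree at most $r$, with inner product $\pE[ff']$. Let $\mathbf e_0$ and $(\mathbf e_x)_{x\in V}$ be an orthonormal basis of $\mathbb C^{n+1}$. Let $\cH$ be the real vector space of functions $\Omega\to\mathbb C^{n+1}$ of degree at most $5$, with inner product $\pE[\mathrm{Re}\sum_j f_j\overline{f'_j}]$. We factor out the vectors of norm zero, so all three spaces are Euclidean and have polynomial dimension.

Fix an order on $V$ and let $\omega=e^{2\pi i/3}$. We use the following functions of $\sigma$.
\begin{itemize}
\item $v_x$ equals $\omega^{\sigma_x}\mathbf e_0$ if $x$ is colored, and $\mathbf e_x$ otherwise. It is a unit vector of $\cH$.
\item For an edge $xy$ with both ends colored, $a_{xy}$ is the element of $\{-1,1\}$ congruent to $\sigma_y-\sigma_x$ modulo $3$. If an end is uncolored, $a_{xy}$ is $1$ for $x<y$ and $-1$ for $x>y$. Thus $a_{xy}=-a_{yx}$ is a unit vector of $\cR_2$.
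\item For colored $x$ and $z$, $d_{xz}$ is the element of $\{-2,0,2\}$ congruent to $\sigma_z-\sigma_x$. Otherwise $d_{xz}=0$.
\item $e_{xz}=\mathbf 1(\sigma_x=\sigma_z\ne *)$.
\end{itemize}
Since $v_x$ and $a_{xy}$ have length one at every $\sigma$, pointwise multiplication gives isometric embeddings
\[
J_x:\cR_2\to\cH,\ f\mapsto i f v_x,\qquad
R_x:\cR_4\to\cH,\ f\mapsto f v_x,\qquad
T_{xy}:\cR_2\to\cR_4,\ f\mapsto a_{xy}f .
\]
The images of $J_x$ and $R_x$ are orthogonal. A star denotes the adjoint.

\begin{lemma}\label{lem:geom}
Let $xy$ and $yz$ be edges, possibly with $z=x$, and suppose $w_x,w_y,w_z\le\gamma$. Put $a=a_{xy}$ and $b=a_{yz}$.
\begin{enumerate}
\item[(a)] $|J_x^*h|^2+|J_y^*h|^2\le\frac32|h|^2$ for every $h\in\cH$.
\item[(b)] $\ip{v_x}{v_y}=-\frac12+O(\gamma)$, and each of the following vectors has norm $O(\sqrt\gamma)$:
\[
v_x+2v_y-\sqrt3J_xa,\qquad d_{xz}-(a+b),\qquad
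\tfrac4{\sqrt3}(v_x-v_z)-J_x(a+b)-\sqrt3R_x(1+ab).
\]
\item[(c)] $\pE[e_{xz}]\ge\frac12-\frac12\ip ab-3\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\iota$ indicate that $x$ and $y$ are both colored. At every $\sigma$, the Hermitian product of $v_x$ and $v_y$ has real part $-\iota/2$. This gives the estimate for $\ip{v_x}{v_y}$. For $f,f'\in\cR_2$ it also gives
\[
|J_xf+J_yf'|^2=|f|^2+|f'|^2-\ip{\iota f}{f'}\le\tfrac32\big(|f|^2+|f'|^2\big),
\]
because $|\iota f|^2=|f|^2-|(1-\iota)f|^2\le|f|^2$. A linear map and its adjoint have the same norm, so (a) follows.

When $x,y,z$ are all colored, we have $v_y=\omega^av_x$ and $v_z=\omega^{a+b}v_x$, where
\[
\omega^a=-\tfrac12+\tfrac{\sqrt3}2ia,\qquad
\omega^{a+b}=\tfrac14-\tfrac34ab-\tfrac{\sqrt3}4i(a+b).
\]
In that case the three functions in (b) vanish, and $e_{xz}=(1-ab)/2$. Let $\beta$ count the uncolored vertices among $x,y,z$, so that $\pE[\beta]\le3\gamma$. Pointwise, each function in (b) has squared length $O(\beta)$, and $e_{xz}\ge(1-ab)/2-\beta$. These inequalities involve at most three coordinates, so we may apply $\pE$ to them.
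\end{proof}

\paragraph{Removing negative correlations.}
The next lemma uses random hyperplanes, as in \cite{GW95,KMS98}, to split a distribution into parts with few obtuse pairs.

\begin{lemma}\label{lem:hash}
Let $\nu$ be a distribution on a finite set of unit vectors, let $\delta\in(0,1)$, and put $k=\lceil\delta^{-2}\rceil$. The set has a partition into at most $2^k$ parts with the following property. Choose a part with probability equal to its mass, and draw $f,f'$ independently from $\nu$ conditioned on that part. Then $\Pr[\ip f{f'}<-\delta]\le\pi\delta$.
\end{lemma}

\begin{proof}
Partition the set by $k$ independent random hyperplanes through the origin. Call a pair bad if its inner product is below $-\delta$. One hyperplane fails to separate a bad pair with probability at most $\frac12-\frac\delta\pi\le\frac12e^{-2\delta/\pi}$. Let $\nu_j$ be the mass of part $j$, and let $\beta_j\le\nu_j^2$ be the $\nu\otimes\nu$ mass of the bad pairs inside it. For some choice of hyperplanes, $\sum_j\beta_j\le2^{-k}e^{-2k\delta/\pi}$. The probability in the statement is then
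\[
\sum_{j:\nu_j>0}\frac{\beta_j}{\nu_j}\le\sum_j\sqrt{\beta_j}\le\Big(2^k\sum_j\beta_j\Big)^{1/2}\le e^{-1/(\pi\delta)}\le\pi\delta.\qedhere
\]
\end{proof}

\paragraph{Entropy and Brownian motion.}
All Brownian motions are standard and run over the time interval $[0,1]$. We write $W_{\le s}$ for the path of $W$ up to time $s$. For vector valued processes we put
\[
\pip{f}{f'}=\int_0^1\E\ip{f_s}{f'_s}\,ds,\qquad \|f\|^2=\pip ff .
\]
A random vector is regarded as a process that is constant in time. The random variables $X,Y,Z$ always take finitely many values.

For a random vector $g$, let $D(g\mid X)$ be the relative entropy of its law given $X$ with respect to the standard Gaussian measure, averaged over $X$. For a random path we use the same notation, with Wiener measure as the reference. The chain rule gives
\begin{equation}\label{eq:chain}
D(g\mid X,Y)-D(g\mid X)=I(Y;g\mid X)\le H(Y\mid X).
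\end{equation}
We use three standard facts. For (a) and (b), see \cite{Fol85}, \cite[Theorem 2 and Proposition 1]{Leh13} and \cite[Section 2]{EL18}, applied to each value of $X$. Part (c) is the spectral gap of the Ornstein--Uhlenbeck operator, which multiplies the $j$th Wiener chaos by $c^j$ \cite{Jan97}.

\begin{fact}\label{fact:bm}
\begin{enumerate}
\item[(a)] Suppose $g$ has a bounded density with respect to the standard Gaussian measure. Let $\Gamma_s$ be $sg$ plus a Brownian bridge independent of $(X,g)$. Define the \emph{F\"ollmer drift given $X$} by
\[
\chi_s=\frac{\E[g-\Gamma_s\mid X,\Gamma_{\le s}]}{1-s}.
\]
Then $\Gamma_s-\int_0^s\chi_r\,dr$ is a Brownian motion for the filtration generated by $(X,\Gamma_{\le s})$. In particular it is independent of $X$. Moreover $\|\chi\|^2=2D(g\mid X)$.
\item[(b)] Let $B$ be a Brownian motion for a filtration in which $X$ is known at time $0$, and let $u$ be adapted. Then the path $\Gamma_s=B_s+\int_0^su_r\,dr$ satisfies $D(\Gamma\mid X)\le\frac12\|u\|^2$.
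\item[(c)] Let $B,B'$ be independent Brownian motions, let $c^2+\bar c^2=1$, and let $F$ be a bounded vector valued function of a path. Then
\[
\E\big|\E[F(cB+\bar cB')\mid B]\big|^2\le\bar c^2\,|\E F(B)|^2+c^2\,\E|F(B)|^2 .
\]
\end{enumerate}
\end{fact}

The next two lemmas turn correlation with a Brownian motion into entropy. Predictability helps in the first and hurts in the second.

\begin{lemma}\label{lem:info}
Let $W$ be a Brownian motion independent of $X$. Let the vector $\phi$ be a function of $(X,Z)$, and let $\psi$ be a bounded process adapted to $(X,W_{\le s})$. Then
\[
I(Z;W\mid X)\ge\E\ip{\phi}{W_1}-\tfrac12\|\phi-\psi\|^2 .
\]
\end{lemma}

\begin{proof}
Condition on $X$, and for each value $z$ put
\[
F(z,W)=\ip{\phi(z)}{W_1}-\int_0^1\ip{\psi_s}{dW_s}-\frac12\int_0^1|\phi(z)-\psi_s|^2ds .
\]
For fixed $z$, the variable $e^{F(z,W)}$ is the final value of an exponential martingale with bounded integrand, so it has mean one. Hence $e^F$ has mean one under the product of the laws of $Z$ and $W$. The variational formula for relative entropy gives $I(Z;W)\ge\E F(Z,W)$. The It\^o integral has mean zero. Now average over $X$.
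\end{proof}

\begin{lemma}\label{lem:exchange}
Let $X$ and $Z$ have the same law, and let $v$ map their values to vectors. Let $\Xi$ be a Brownian motion independent of $X$, and put $\Delta_s=\E[v(Z)-v(X)\mid X,\Xi_{\le s}]$. Then
\[
\E\ip{\Xi_1}{v(Z)-v(X)}\le\sqrt{2H(X)}\,\|\Delta\| .
\]
\end{lemma}

\begin{proof}
Both sides depend only on the joint law of $(X,\Xi,Z)$, which we realize as follows. Among all couplings of $X$ with a standard Gaussian vector $g$, take one that maximizes $\E\ip g{v(X)}$ to within $\varepsilon>0$. Fact~\ref{fact:bm}(a) gives $g=\Xi_1+\int_0^1\chi_s\,ds$, where $\Xi$ is a Brownian motion independent of $X$ and $\|\chi\|^2=2I(X;g)\le2H(X)$. Using fresh randomness, draw $Z$ from its prescribed conditional law given $(X,\Xi)$.

The increments of $\Xi$ after time $s$ are independent of $(X,\Gamma_{\le s})$. Therefore $\E[v(Z)-v(X)\mid X,\Gamma_{\le s}]=\Delta_s$. Since $(Z,g)$ is another coupling of the same two laws,
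\[
\varepsilon\ge\E\ip g{v(Z)-v(X)}=\E\ip{\Xi_1}{v(Z)-v(X)}+\pip{\chi}{\Delta}.
\]
Apply Cauchy--Schwarz and let $\varepsilon\to0$.
\end{proof}

\section{Approximation Algorithm for Partial 3-Coloring}

This section gives the algorithm and proves its guarantee, apart from Theorem~\ref{thm:dichotomy}, which is proved in Section~\ref{sec:analysis}.

\begin{mainagain}
Given a $(1-\epsilon)$-partially $3$-colorable graph and a rational $\gamma\in(0,1]$, one can in randomized polynomial time delete at most $(2\epsilon/\gamma)n$ vertices and, with high probability, color the rest with $O(n^{0.1398+C\sqrt\gamma})$ colors.
\end{mainagain}

The procedure $\Round(U,(f_z),\tau)$ of \cite{KMS98,ACC06} takes a vertex set $U$, a unit vector $f_z$ for each $z\in U$, and a threshold $\tau$. It draws a standard Gaussian vector $g$ and forms $U_g=\{z\in U:\ip g{f_z}\ge\tau\}$. It builds a maximal matching $\cM(g)$ of $G[U_g]$ greedily, in a fixed order. It returns the unmatched vertices of $U_g$, which form an independent set.

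Let $C_0\ge2$ be the absolute constant of Theorem~\ref{thm:dichotomy}. For a set $U$ of $m\ge2$ vertices, define
\begin{equation}\label{eq:params}
\delta=\sqrt\gamma+(\ln m)^{-1/4},\qquad \theta=0.13975+C_0\delta,\qquad
t=\sqrt{2\theta\ln m},\qquad t'=\sqrt{48\,\delta\ln m}.
\end{equation}
For $x\in U$, let
\[
\Cp(x)=\{z\in U:\pE[e_{xz}]\ge\tfrac12-4\delta\}.
\]
If $\theta\le1$, then $\delta\le1/2$, $\ln m\ge16$ and $t,t'\ge1$. In that case constant and polylogarithmic factors in $m$ are $m^{O(\delta)}$.

\begin{algorithm}[ht]
\DontPrintSemicolon
Compute a pseudo-coloring that minimizes $\sum_{x\in V}w_x$ to within $\gamma/4$\;
\emph{(i) Thresholding:} set $S\gets\{x:w_x>\gamma\}$ and $U\gets V\setminus S$\;
\While{$U\ne\emptyset$}{
  Start a list of candidate sets with one singleton from $U$\;
  \If{$|U|\ge2$ and the parameters \eqref{eq:params} satisfy $\theta\le1$}{
    \emph{(ii) Rounding the caps:} for each $x\in U$, add the outputs of $n^2$ runs of $\Round(\Cp(x),(2e_{xz}-1)_z,t')$\;
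    \emph{(iii) Rounding the whole graph:} add the outputs of $n^2$ runs of $\Round(U,(v_z)_z,t)$\;
  }
  Give a new color to a largest candidate, and remove it from $U$\;
}
\caption{Coloring a partially $3$-colorable graph}\label{alg:main}
\end{algorithm}

We treat the three steps of Algorithm~\ref{alg:main} in order.

\begin{claim}[Thresholding]\label{cl:threshold}
$|S|\le2\epsilon n/\gamma$.
\end{claim}

\begin{proof}
Some $\sigma\in\Omega$ leaves at most $\epsilon n$ vertices uncolored, and evaluation at $\sigma$ is a pseudo-coloring. Hence $\gamma|S|\le\sum_xw_x\le\epsilon n+\gamma/4$. If $S$ is nonempty, then $\gamma/4\le\gamma|S|/4$, so $|S|\le\frac43\epsilon n/\gamma$.
\end{proof}

\begin{claim}[Rounding a cap]\label{cl:cap}
One run of step (ii) on $\Cp(x)$ returns a set of expected size at least $|\Cp(x)|\,m^{-O(\delta)}-1$.
\end{claim}

\begin{proof}
The functions $f_z=2e_{xz}-1$ are unit vectors of $\cR_2$. For an edge $zz'$, the product $e_{xz}e_{xz'}$ vanishes on $\Omega$. So if both ends lie in $\Cp(x)$, then
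\[
|f_z+f_{z'}|^2=4\,\pE[1-e_{xz}-e_{xz'}]\le32\delta .
\]
Both ends pass the threshold only if $\ip g{f_z+f_{z'}}\ge2t'$. This has probability at most $\exp(-(2t')^2/(64\delta))=m^{-3}$. The expected number of matched vertices is therefore at most $1$. Each vertex passes with probability $\tail(t')\ge m^{-O(\delta)}$.
\end{proof}

Our main technical result says that step (iii) succeeds whenever all caps are small.

\begin{theorem}\label{thm:dichotomy}
The following holds if the absolute constant $C_0$ is large enough. Let $U$ be a set of $m\ge2$ vertices, each of weight at most $\gamma$, and suppose $\theta\le1$. Then either some $x\in U$ has $|\Cp(x)|\ge m^{1-\theta}$, or $\Round(U,(v_z),t)$ returns a set of expected size at least $\frac12m\tail(t)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The algorithm runs in polynomial time, its coloring is proper, and Claim~\ref{cl:threshold} bounds $|S|$. Consider an iteration with $|U|=m\ge2$. We show that it finds a candidate of size at least $m^{1-0.13975-O(\delta)}$ with probability at least $1-e^{-n/2}$.

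If $\theta>1$, the singleton is large enough. Otherwise apply Theorem~\ref{thm:dichotomy} and Claim~\ref{cl:cap}. For one of the calls to $\Round$, the maximum of $1$ and the output size has mean at least $m^{1-\theta-O(\delta)}$. A random variable with values in $[1,n]$ is at least half its mean with probability at least $1/(2n)$. So $n^2$ runs suffice.

The term $O((\ln m)^{-1/4})$ in the exponent is below $0.00005$ once $m$ exceeds an absolute constant. Thus, with probability at least $1-ne^{-n/2}$, every iteration removes $\Omega(m^{1-\beta})$ vertices, where $\beta=0.1398+C\sqrt\gamma$ and $C$ is absolute. We may assume $\beta<1$. Halving $m$ then takes $O(m^\beta)$ colors, and summing the geometric series gives $O(n^\beta)$.
\end{proof}

\section{Analysis of the Rounding}\label{sec:analysis}

We now prove Theorem~\ref{thm:dichotomy}. Assume that both of its alternatives fail. Put
\[
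\lambda=\sqrt3\,t,\qquad L=\frac{2\ln m}{\lambda^2}=\frac1{3\theta},\qquad k=\lceil\delta^{-2}\rceil .
\]
Then $\frac13\le L\le3$ and $k+\ln(12t)=O(\sqrt{\ln m})=O(\delta^2\lambda^2)$.

For numbers, $\approx$, $\lesssim$ and $\gtrsim$ denote relations that hold up to an additive $O(\delta)$. For processes, $f\approx f'$ means $\|f-f'\|=O(\delta)$. The implied constants are absolute and do not depend on $C_0$, since until the last step we use only $0.13\le\theta\le1$ and $\delta\le1/2$. We will show that $156L\gtrsim372.13$, which contradicts the choice of $\theta$.

\subsection{A random edge}

Define a random triple $(x,y,g)$, where $x,y\in U$ and $g\in\cH$, as follows. Its density, with respect to counting measure on ordered pairs and the standard Gaussian measure, is proportional to $\mathbf 1(\{x,y\}\in\cM(g))$. Then $xy$ is always an edge, $\ip g{v_x}\ge t$, and the law is invariant under exchanging $x$ and $y$.

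The normalizing constant is the expected number of matched vertices, which by assumption is at least $\frac12m\tail(t)$. Each vertex has at most one partner in $\cM(g)$. So $(x,g)$ has density at most $2/\tail(t)$ with respect to the product of the uniform measure on $U$ and the Gaussian measure. By the chain rule,
\begin{equation}\label{eq:Dx}
D(g\mid x)\le\ln\frac2{\tail(t)}\le\frac{t^2}2+\ln(12t).
\end{equation}

For each value of $x$, apply Lemma~\ref{lem:hash} to the law of $a_{xy}$ given $x$. Let $j(x,y)\in\{1,\dots,2^k\}$ be the part containing $a_{xy}$. Define the \emph{labeled vertices}
\[
X=(x,j(x,y)),\qquad Y=(y,j(y,x)),
\]
and put $a=a_{xy}$. The pairs $(X,Y)$ and $(x,y)$ determine each other, and $(X,Y,g)$ has the same law as $(Y,X,g)$. A lower case letter always denotes the vertex underlying a labeled vertex.

Let $\Gamma_s$ be $sg$ plus an independent Brownian bridge, and let $\cF_s$ be generated by $(X,Y,\Gamma_{\le s})$.

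\begin{lemma}\label{lem:edge}
There are $\cR_2$-valued processes $B,W,u$, adapted to $(\cF_s)$, with $W_s=B_s+\lambda\int_0^su_r\,dr$ and the following properties.
\begin{enumerate}
\item[(a)] $B$ is a Brownian motion for $(\cF_s)$, and $W$ is a Brownian motion independent of $X$.
\item[(b)] $\E[u_s\mid X,W_{\le s}]=0$, $\|u\|=O(1)$, and $\pip ua\approx1$.
\item[(c)] $\dfrac2{\lambda^2}H(Y\mid X)\gtrsim\dfrac43\|u\|^2-\dfrac13$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi$ be the F\"ollmer drift given $(X,Y)$, and let $\bar\chi$ be the F\"ollmer drift given $X$. By the tower rule, $\bar\chi_s=\E[\chi_s\mid X,\Gamma_{\le s}]$. Put $h=(\chi-\bar\chi)/\lambda$ and
\[
B_s=J_x^*\Big(\Gamma_s-\int_0^s\chi_r\,dr\Big),\qquad
W_s=J_x^*\Big(\Gamma_s-\int_0^s\bar\chi_r\,dr\Big),\qquad u=J_x^*h .
\]
Since $J_x^*J_x$ is the identity, (a) follows from Fact~\ref{fact:bm}(a). We have $\E[h_s\mid X,\Gamma_{\le s}]=0$, and $W_{\le s}$ is a function of $(X,\Gamma_{\le s})$. This gives the first part of (b). By orthogonality and \eqref{eq:chain},
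\begin{equation}\label{eq:h}
\|h\|^2=\frac{\|\chi\|^2-\|\bar\chi\|^2}{\lambda^2}\le\frac2{\lambda^2}H(Y\mid X)\le L ,
\end{equation}
so $\|u\|\le\|h\|=O(1)$.

Next we locate $\bar\chi$. By \eqref{eq:chain} and \eqref{eq:Dx}, $\|\bar\chi\|^2=2D(g\mid X)\le t^2+2\ln(12t)+2k$. Also $\pip{\bar\chi}{v_x}=\E\ip g{v_x}\ge t$. Expanding the square gives
\begin{equation}\label{eq:chibar}
\|\bar\chi-tv_x\|^2\le2\ln(12t)+2k=O(\delta^2\lambda^2),\qquad\text{that is,}\qquad \bar\chi/\lambda\approx v_x/\sqrt3 .
\end{equation}
By symmetry, $\pip\chi{v_y}=\E\ip g{v_y}=\E\ip g{v_x}=\pip{\bar\chi}{v_x}$. Therefore
\[
\pip h{v_y}=\pip{\bar\chi/\lambda}{v_x-v_y}\approx\tfrac{\sqrt3}2,\qquad\text{while}\qquad\pip h{v_x}=0 .
\]
Lemma~\ref{lem:geom}(b) gives $J_xa\approx(v_x+2v_y)/\sqrt3$. So $\pip ua=\pip h{J_xa}\approx1$, which completes (b).

For (c), consider
\[
\eta=\frac\chi\lambda-\frac2{\sqrt3}(v_x+v_y).
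\]
As a function of $(x,y,\Gamma)$, this is symmetric in $x$ and $y$. Hence $\|J_x^*\eta\|=\|J_y^*\eta\|$, and Lemma~\ref{lem:geom}(a) yields $\|J_x^*\eta\|^2\le\frac34\|\eta\|^2$. By \eqref{eq:chibar} and Lemma~\ref{lem:geom}(b), $\eta\approx h-J_xa$, and so $J_x^*\eta\approx u-a$. Using $\pip h{J_xa}=\pip ua\approx1$, we obtain
\[
\|u\|^2-1\approx\|u-a\|^2\lesssim\tfrac34\|h-J_xa\|^2\approx\tfrac34\big(\|h\|^2-1\big).
\]
Together with \eqref{eq:h}, this proves (c).
\end{proof}

\subsection{The second step}

The path $W$ steers the step from $X$ to $Y$. We steer the next step by a mixture of $B$ and new noise. Fix
\[
c=\tfrac35,\qquad\bar c=\tfrac45 .
\]
Let $N$ be a Brownian motion in $\cR_4$ independent of $\cF_1$, and let $\cF'_s$ be generated by $\cF_s$ and $N_{\le s}$. Put
\[
B'=T_{xy}^*N,\qquad W'=cB+\bar cB',\qquad W''=\bar cB-cB' .
\]
Since $T_{xy}$ is an isometry, $B'$ is a Brownian motion in $\cR_2$ independent of $\cF_1$. It follows that $(W',W'')$ is a Brownian motion in $\cR_2\oplus\cR_2$ for $(\cF_s')$. In particular it is independent of $(X,Y)$.

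Let $Q(\cdot\mid X,W)$ be the conditional law of $Y$ given $X$ and the path $W$. Using fresh randomness, draw a labeled vertex
\[
Z\sim Q(\cdot\mid Y,W'),\qquad\text{and put } b=a_{yz}.
\]
Then $(Y,W',Z)$ has the same law as $(X,W,Y)$, and it is independent of $W''$. Moreover, given $Y$, the variables $X$ and $Z$ are independent and identically distributed. This holds because $W'$ is independent of $(X,Y)$ and the law of $(X,Y)$ is symmetric.

Define two orthogonal projections on processes by
\[
(Pf)_s=\E[f_s\mid X,W_{\le s}],\qquad (P'f)_s=\E[f_s\mid X,W_{\le s},N_{\le s}].
\]
We will use the predictions
\[
\bar a=Pa,\qquad M_s=\E[b\mid\cF_s],\qquad M'_s=\E[b\mid\cF'_s]
\]
and the four numbers
\[
q_0=\E\big|\E[a\mid X]\big|^2,\qquad q=\|\bar a\|^2,\qquad p=\|P(a+b)\|^2,\qquad \ell=\pip uM .
\]
By the tower rule, $P(a+b)=\bar a+PM$. The number $\ell$ measures the interference between the two steps.

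\begin{claim}\label{cl:moments}
The following hold.
\begin{enumerate}
\item[(a)] $0\le q_0\le q$ and $\pip aM=\E\ip ab=-q_0$.
\item[(b)] $\|M'\|^2=q$ and $\|M\|^2\le\bar c^2q_0+c^2q$.
\item[(c)] $\frac1\lambda\E\ip{a+b}{W_1}\approx1+c+\ell$ and $\frac1\lambda\E\ip{ab}{N_1}\approx\bar c$.
\end{enumerate}
\end{claim}

\begin{proof}
(a) Jensen's inequality gives $q_0\le q$. Since $a$ is $\cF_0$-measurable, $\pip aM=\E\ip ab$. Given $Y$, the vectors $-a=a_{yx}$ and $b=a_{yz}$ are independent and identically distributed. So $\E\ip ab=-\E|\E[b\mid Y]|^2=-q_0$.

(b) Write $\bar a_s=A_s(X,W_{\le s})$. The function $A_s$ is obtained from $A_1$ by averaging over the Brownian increments after time $s$. By construction $M'_1=A_1(Y,W')$. Since $W'$ is a Brownian motion for $(\cF'_s)$, it follows that $M'_s=A_s(Y,W'_{\le s})$. This has the law of $\bar a_s$, so $\|M'\|^2=q$.

Since $B'$ is independent of $\cF_1$, we get $M_s$ by averaging $A_s(Y,(cB+\bar cB')_{\le s})$ over $B'$. Apply Fact~\ref{fact:bm}(c) conditionally on $Y$, and then average over $Y$ and $s$.

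(c) As $B$ is independent of $a$, we have $\E\ip a{W_1}=\lambda\pip ua$. By equality of laws, $\E\ip b{W'_1}$ has the same value. Also $\E\ip b{W''_1}=0$. From $B=cW'+\bar cW''$ and $B'=\bar cW'-cW''$ we get
\[
\E\ip b{B_1}=c\lambda\pip ua,\qquad \E\ip{ab}{N_1}=\E\ip b{B'_1}=\bar c\lambda\pip ua .
\]
Since $u$ is adapted to $(\cF_s)$, we have $\E\ip b{W_1}=\E\ip b{B_1}+\lambda\pip uM$. Now use $\pip ua\approx1$.
\end{proof}

\subsection{The entropy of a cap}

\begin{lemma}\label{lem:A}
For $\alpha\in[0,1]$,
\[
L\gtrsim2\alpha(1+c+\ell)-\alpha^2(2-2q_0-p)+\big(\tfrac43-c^2\big)\|u\|^2 .
\]
\end{lemma}

\begin{proof}
We bound $H(Z\mid X)$ from both sides.

\emph{Upper bound.} Given $Y$, the vectors $-a$ and $b$ are independent samples from one part of the partition chosen at $y$. By Lemma~\ref{lem:hash}, $\ip ab\le\delta$ with probability at least $1-\pi\delta$. On this event, Lemma~\ref{lem:geom}(c) shows that $z\in\Cp(x)$. To describe $Z$, give its label, say whether $z\in\Cp(x)$, and then give $z$. Every cap has fewer than $m^{1-\theta}$ vertices, so
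\[
H(Z\mid X)\le(k+1)\ln2+(1-\theta)\ln m+\pi\delta\ln m .
\]
Since $\theta L=\frac13$, this says that
\begin{equation}\label{eq:upper}
\frac2{\lambda^2}H(Z\mid X)\lesssim L-\frac13 .
\end{equation}

\emph{Lower bound.} The pair $(X,W)$ is $\cF_1$-measurable, and the law of $Z$ given $\cF_1$ depends only on $(Y,B)$. Hence $H(Z\mid X,W)\ge H(Z\mid Y,B)$. Since $H(Z\mid Y)=H(Y\mid X)$, we get
\begin{equation}\label{eq:split}
H(Z\mid X)\ge I(Z;W\mid X)+H(Y\mid X)-I(Z;B\mid Y).
\end{equation}

For the first term, apply Lemma~\ref{lem:info} with $\phi=\alpha\lambda d_{xz}$ and $\psi=\alpha\lambda P(a+b)$. The vector $d_{xz}-(a+b)$ takes at most $m^3$ values, each of norm $O(\delta)$. By \eqref{eq:max}, its expected inner product with $W_1$ is $O(\delta\lambda)$. Also $\|a+b-P(a+b)\|^2=2-2q_0-p$ by Claim~\ref{cl:moments}(a). So Claim~\ref{cl:moments}(c) gives
\begin{equation}\label{eq:first}
\frac2{\lambda^2}I(Z;W\mid X)\gtrsim2\alpha(1+c+\ell)-\alpha^2(2-2q_0-p).
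\end{equation}

For the last term, put $\widetilde W=cW+\bar cB'$. Since $B=cW'+\bar cW''$, the triple $(Y,Z,B)$ has the same law as $(X,Y,\widetilde W)$. The path $\widetilde W$ is a Brownian motion independent of $X$, and $\widetilde W_s=W'_s+c\lambda\int_0^su_r\,dr$. By Fact~\ref{fact:bm}(b) for the filtration $(\cF'_s)$,
\begin{equation}\label{eq:third}
I(Z;B\mid Y)=I(Y;\widetilde W\mid X)=D(\widetilde W\mid X,Y)\le\tfrac12c^2\lambda^2\|u\|^2 .
\end{equation}
Substitute \eqref{eq:first}, \eqref{eq:third} and Lemma~\ref{lem:edge}(c) into \eqref{eq:split}, and compare with \eqref{eq:upper}. The two terms $-\frac13$ cancel.
\end{proof}

\subsection{The entropy of the whole graph}

\begin{lemma}\label{lem:B}
For $\kappa\in[0,1]$,
\[
L\gtrsim2\kappa\big(1+c+\sqrt3\,\bar c+\ell\big)-\kappa^2\big(3-6q_0+4q+p-\|M\|^2\big).
\]
\end{lemma}

\begin{proof}
Take a new independent Brownian motion in $\cH$, and let $\Xi^\perp$ be its projection onto the orthogonal complement of the images of $J_x$ and $R_x$. Put
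\[
\Xi=-J_xW-R_xN+\Xi^\perp .
\]
Given $X$, the paths $W$ and $N$ are independent Brownian motions. The maps $J_x$ and $R_x$ are isometries with orthogonal images. So $\Xi$ is a Brownian motion in $\cH$ independent of $X$. Given $X$, the path $\Xi^\perp$ is independent of everything constructed earlier. For functions of $(X,Y,Z)$, conditioning on $(X,\Xi_{\le s})$ is therefore the same as applying $P'$.

Apply Lemma~\ref{lem:exchange} with $v(X)=\frac4{\sqrt3}v_x$. By Lemma~\ref{lem:geom}(b),
\[
v(Z)-v(X)=-J_x(a+b)-\sqrt3R_x(1+ab)+\xi,
\]
where $\xi$ takes at most $m^3$ values, each of norm $O(\delta)$. By \eqref{eq:max}, Claim~\ref{cl:moments}(c) and $\E\ip1{N_1}=0$,
\[
\tfrac1\lambda\E\ip{\Xi_1}{v(Z)-v(X)}\approx1+c+\ell+\sqrt3\,\bar c .
\]
The process $\Delta$ of Lemma~\ref{lem:exchange} satisfies
\[
\|\Delta\|^2\approx\|P'(a+b)\|^2+3\|1+P'(ab)\|^2 .
\]

We bound these two norms. Since $N$ is independent of $\cF_1$, we have $P'(a+M)=P(a+M)=P(a+b)$. Together with $P'b=P'M'$, this gives
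\[
P'(a+b)=P(a+b)+P'(M'-M).
\]
The process $M'-M$ is orthogonal to every process adapted to $(\cF_s)$. So the two summands are orthogonal, and
\[
\|P'(a+b)\|^2\le p+\|M'-M\|^2=p+q-\|M\|^2 .
\]
Next, $P'(ab)=P'(T_{xy}M')$ has squared norm at most $\|M'\|^2=q$, and $\pip1{P'(ab)}=\E\ip ab=-q_0$. Thus $\|1+P'(ab)\|^2\le1-2q_0+q$. Altogether,
\[
\|\Delta\|^2\lesssim3-6q_0+4q+p-\|M\|^2 .
\]
Finally, $H(X)\le\ln m+k\ln2$, so $2H(X)/\lambda^2\lesssim L$. Lemma~\ref{lem:exchange} and the AM--GM inequality give
\[
2\kappa\big(1+c+\sqrt3\,\bar c+\ell\big)\lesssim2\kappa\sqrt{2H(X)/\lambda^2}\;\|\Delta\|\lesssim L+\kappa^2\|\Delta\|^2 .\qedhere
\]
\end{proof}

\subsection{Putting things together}

Add $120$ times Lemma~\ref{lem:A} with $\alpha=9/10$ to $36$ times Lemma~\ref{lem:B} with $\kappa=5/6$. With $c=3/5$ and $\bar c=4/5$, this gives
\begin{equation}\label{eq:sum}
156L\gtrsim172.2+48\sqrt3+276\,\ell+344.4\,q_0+72.2\,p-100\,q+25\|M\|^2+116.8\|u\|^2 .
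\end{equation}
All decimals in this subsection are exact.

Put $\bar M=PM$, $\mu=\pip{\bar a}{\bar M}$ and $\zeta=u-a+\bar a$. Lemma~\ref{lem:edge}(b) gives $P\zeta=0$, so $\zeta$ is orthogonal to $\bar a$ and to $\bar M$. Using $\pip ua\approx1$ and $\pip aM=-q_0$, we get
\begin{align*}
\|u\|^2&\approx1+\|u-a\|^2=1+q+\|\zeta\|^2,\\
\ell&=\pip\zeta{M-\bar M}-q_0-\mu,\\
p&=q+2\mu+\|\bar M\|^2 .
\end{align*}
Substituting into \eqref{eq:sum} yields $156L\gtrsim289+48\sqrt3+\Lambda$, where
\[
\Lambda=116.8\|\zeta\|^2+276\pip\zeta{M-\bar M}+72.2\|\bar M\|^2-131.6\,\mu+25\|M\|^2+89\,q+68.4\,q_0 .
\]

We claim that $\Lambda\ge0$. Since $138^2\le116.8\cdot163.1$ and $65.8^2\le235.3\cdot18.5$, completing squares gives
\begin{align*}
116.8\|\zeta\|^2+276\pip\zeta{M-\bar M}&\ge-163.1\|M-\bar M\|^2=-163.1\|M\|^2+163.1\|\bar M\|^2,\\
235.3\|\bar M\|^2-131.6\,\mu&\ge-18.5\,q .
\end{align*}
Claim~\ref{cl:moments} gives $\|M\|^2\le0.64\,q_0+0.36\,q$ and $0\le q_0\le q$. Therefore
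\[
\Lambda\ge70.5\,q+68.4\,q_0-138.1\|M\|^2\ge20.784\,q-19.984\,q_0\ge0 .
\]

Now $156L=52/\theta$ and $289+48\sqrt3>372.13$. We have shown that $52/\theta\ge372.13-C_1\delta$, for an absolute constant $C_1$ that does not depend on $C_0$. Multiply by $\theta\le1$, and note that $372.13\cdot0.13975>52$. We obtain
\[
52\ge372.13\,\theta-C_1\delta>52+(372.13\,C_0-C_1)\,\delta .
\]
This is false for $C_0=\max\{2,C_1\}$. The contradiction proves Theorem~\ref{thm:dichotomy}, and with it Theorem~\ref{thm:main}.\qed

\section{Conclusion}

We have shown that a partially $3$-colorable graph can be colored with $O(n^{0.14})$ colors after deleting a constant multiple of the number of bad vertices. The proof needs no degree reduction, and it also improves the bound for $3$-colorable graphs.

We do not expect the exponent to be tight for this algorithm. Longer walks, or the local maximum rounding of \cite{DKYY26}, may lower it. The constant in the $O(\epsilon n)$ of Corollary~\ref{cor:partial} is large, and we have not tried to optimize it. Our proof also relies on the fact that a color difference along an edge is a sign, which is special to three colors. It would be interesting to find a substitute for partially $k$-colorable graphs with $k\ge4$.

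\end{document}
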